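\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Hm}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\step}[1]{\par\medskip\noindent{\it Step #1}:}

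\title[Sharp $L^1$-bubbling into Wulff shapes]{A sharp bubbling estimate with $L^1$-almost constant mean curvature for every convex integrand}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Lipschitz set whose anisotropic mean curvature is close to a constant in $L^1$ is close in measure to a finite family of equal Wulff shapes, with the optimal, linear, rate. The integrand is an arbitrary convex one, and may be crystalline or non-symmetric. No mean convexity and no bounds on diameter or energy are assumed, and the constant depends on the dimension alone. A version for sets of finite perimeter holds with a variational deficit.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
A boundary with almost constant mean curvature need not be close to a sphere, because it may split into several bubbles of equal size. Delgadino, Maggi, Mihaila and Neumayer \cite[Theorems 1.1 and 1.4]{DMMN} described this phenomenon for anisotropic surface energies. They proved that smooth sets whose anisotropic mean curvature converges to a constant in $L^2$ accumulate only at unions of Wulff shapes. Their theorem assumes uniform mean convexity, together with bounds on diameter and energy, and gives no rate. It lets the integrands degenerate, for instance to a crystalline one, provided the Heintze--Karcher deficit vanishes faster than the ellipticity does.

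Our main result, Theorem \ref{thm main}, replaces this compactness statement by a sharp inequality which needs none of these assumptions. The deviation of the mean curvature is measured in $L^1$, and from one side only. The estimate holds for every convex integrand, and its constant depends neither on the integrand nor on the number of bubbles. Section \ref{sec consequences} gives two consequences, and Section \ref{sec finite} an extension to sets of finite perimeter.

\subsection{Earlier results on bubbling}
We work in $\R^{n+1}$, $n\ge1$. In the Euclidean case, quantitative proximity to a union of balls was proved by Ciraolo and Maggi \cite{CM} for the $C^0$-deviation of the mean curvature, and by Julin and Niinikoski \cite{JN} for the $L^n$-deviation. Poggesi \cite{Pog}, building on \cite{MP}, treated a one-sided $L^1$-deviation, with constants depending on the diameter and on a pointwise lower bound for the mean curvature. All these estimates are of H\"older type. Critical points among sets of finite perimeter were classified in \cite{DM}.

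For smooth elliptic integrands, Alexandrov's theorem was proved in \cite{HLMG} and extended to a class of singular sets in \cite{DKS}; for general norms in the plane see \cite{Mor}. Proximity to a single Wulff shape was estimated by Scheuer and Zhang \cite{SZ}, and with a linear rate in the $L^2$-deviation by Gon\c calves da Silva and Poggesi \cite{GP}. Their constants depend on the integrand and on the regularity of the boundary, and the latter dependence rules out bubbling.

The work closest to ours is that of Santilli \cite{San}. For symmetric integrands he removed mean convexity and fast convergence from the theorem of \cite{DMMN}, assuming that the mean curvatures converge in $L^n$. His result is qualitative. The same question for every $p\ge1$ is stated there as problem (BP).

\subsection{The anisotropic setting and the main theorem}
A {\it convex integrand} is a convex, positively one-homogeneous function $F$ on $\R^{n+1}$ which is positive away from the origin. Its energy and its Wulff shape are
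\[
\F(\Om)=\int_{\pa^*\Om}F(\nu)\,d\Hm^n,\qquad K=\{x:\ x\cdot\xi<F(\xi)\ \text{for all }\xi\ne0\},
\]
where $\nu$ is the outer unit normal. One has $\F(K)=(n+1)|K|$. We call $F$ {\it elliptic} if it is smooth away from the origin and $\na^2F(\xi)$ is positive definite on $\xi^\perp$ for all $\xi\neq0$.

Let $\Om$ be a bounded open set with Lipschitz boundary. We say that $H\in L^1(\pa\Om)$ is an {\it $F$-mean curvature} of $\Om$ if there is a Borel field $N$ on $\pa\Om$, with $N$ in the subdifferential $\pa F(\nu)$ almost everywhere, such that
\begin{equation}\label{def H}
\int_{\pa\Om}F(\nu)\Div X-\nu\cdot\na X[N]\,d\Hm^n=\int_{\pa\Om}H\,X\cdot\nu\,d\Hm^n\qquad\forall X\in C^1_c(\R^{n+1};\R^{n+1}).
\end{equation}
If $F$ and $\Om$ are smooth, this is the first variation formula, and $H=H^F_\Om=\Div^{\pa\Om}(\na F(\nu))$. In the crystalline case $N$ is a Cahn--Hoffman field, compare \cite{BNP}. Then $H$ need not be unique, and any choice may be used below. As in \cite{DMMN}, the reference constant is $H^{F,0}_\Om=n\F(\Om)/((n+1)|\Om|)$, which can be made equal to $n$ by a dilation. Our deficit is
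\[
\delta^+_F(\Om)=\frac1{|K|}\int_{\pa\Om}(n-H)^+\,\big(F(\nu)+F(-\nu)\big)\,d\Hm^n .
\]
The weight is the width of $K$ in the direction $\nu$, so it does not change when $K$ is translated.

\begin{theorem}\label{thm main}
Let $F$ be a convex integrand, and let $\Om\subset\R^{n+1}$ be a bounded open set with Lipschitz boundary and $F$-mean curvature $H\in L^1(\pa\Om)$. Set $\delta=\delta_F^+(\Om)$. If $H^{F,0}_\Om=n$, there are $L\ge0$ and $x_1,\dots,x_L\in\R^{n+1}$ such that
\begin{equation}\label{main}
\int_{\R^{n+1}}\Big|1_\Om-\sum_{i=1}^L1_{x_i+K}\Big|+\big|\F(\Om)-L\,\F(K)\big|\le C(n)\,|K|\,\big(\delta+\delta^{1+1/n}\big).
\end{equation}
Without the normalization $H^{F,0}_\Om=n$, the same holds after adding $C(n)\big(\F(\Om)-(n+1)|\Om|\big)^+$ to the right-hand side.
\end{theorem}

\begin{remark}
Both exponents in \eqref{main} are optimal, for every $F$ and $n$. The set $rK$ has $F$-mean curvature $n/r$, with $N=x/r$, and $\F(rK)-(n+1)|rK|=r^n(1-r)\F(K)$. For small $t$, let $\Om$ be the union of $(1+t)K$ and a distant copy of $(1-t')K$, where the small number $t'$ is fixed by the normalization. Then $\delta=O(t)$, while the left-hand side of \eqref{main} is at least $t|K|$. Next let $\Om$ be the union of $RK$ and $m$ mutually distant copies of $K/2$, where $R^n(R-1)=2^{-n-1}m$ is large. Then $\delta=O(R^n)$, while the small copies contribute at least $R^n(R-1)|K|$ to the left-hand side.
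\end{remark}

\begin{remark}
The integral in \eqref{main} controls both $|\Om\Delta\bigcup_i(x_i+K)|$ and the overlap of the Wulff shapes. Exact disjointness is in general incompatible with a linear rate. Take two Euclidean unit balls with centers at distance $2-t$, and round off the edge of their union. Both $\delta$ and $\F(\Om)-(n+1)|\Om|$ are $O(t^{n/2})$, which is $o(t)$ for $n\ge3$, while the distance from disjoint unions of unit balls is of order $t$.
\end{remark}

We now describe the proof. Its starting point, as in \cite{DMMN,MP,Pog}, is the method of Reilly and Ros \cite{Rei,Ros}. Two obstacles have to be overcome.

First, in Reilly's identity the deviation $n-H$ is multiplied by the square of the flux of the torsion potential, and this flux cannot be bounded uniformly without a lower bound on $H$. We therefore change the equation, so that the flux is at most $5$ on every smooth domain while the potential of $K$ stays the same. A version of Weinberger's $P$-function \cite{Wei} is still a subsolution. Testing with truncations of $P$, we find that the potential solves an eikonal equation up to an error which is linear in the deficit (Proposition \ref{prop eikonal}).

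Second, without ellipticity Reilly's identity controls only the eigenvalues of a non-symmetric matrix. This is the origin of the fast convergence assumption in \cite{DMMN}. We use no Hessian estimate at all. The eikonal equation suffices to locate the bubbles. In each bubble, a contact set argument like that in Cabr\'e's proof of the isoperimetric inequality \cite{Cab} compares the Monge--Amp\`ere measure of the convex envelope of the potential with that of the model. We then apply a linear stability estimate for Minkowski's problem in $\R^{n+2}$, which is uniform over non-degenerate convex bodies (Theorem \ref{thm mink}).

\subsection{Compactness and critical points}\label{sec consequences}
The first consequence improves Theorems 1.1 and 1.4 of \cite{DMMN}, whose hypotheses imply (a) below by H\"older's inequality. It also answers problem (BP) of \cite{San} for Lipschitz sets and every $p\ge1$, under the bounds on diameter and perimeter assumed there.

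\begin{corollary}\label{cor compact}
Let $F_h$ be convex integrands converging pointwise to a convex integrand $F$. Let $\Om_h$ be open sets with Lipschitz boundary, $F_h$-mean curvature $H_h$, and $\sup_h\diam(\Om_h)<\infty$. Assume that either
\[
\text{\rm (a)}\quad H^{F_h,0}_{\Om_h}=n\ \text{ and }\ \int_{\pa\Om_h}(n-H_h)^+\to0,\qquad\text{or}\qquad\text{\rm (b)}\quad\int_{\pa\Om_h}|H_h-n|\to0.
\]
Then, after translating and passing to a subsequence, $\Om_h$ converges in measure to a union of $L\ge0$ disjoint translates of $K$, and $\F_h(\Om_h)\to L\,\F(K)$.
\end{corollary}

The second concerns small volume-constrained critical points of $\F(\Om)+\int_\Om g$. It extends \cite[Theorem 1.3(i)]{DMMN} to crystals and provides a rate.

\begin{corollary}\label{cor critical}
Let $F$ be a convex integrand and $g$ a Lipschitz function. Let $\Om$ be a bounded open Lipschitz set with $F$-mean curvature $\ell-g$ for some $\ell\in\R$. Suppose that $0<|\Om|\le1$, $\F(\Om)^{n+1}\le M|\Om|^n$ and $\diam(\Om)\le M|\Om|^{1/(n+1)}$. Then $\Om^*=(H^{F,0}_\Om/n)\,\Om$ satisfies, for suitable points $x_i$,
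\[
\int_{\R^{n+1}}\Big|1_{\Om^*}-\sum_{i=1}^L1_{x_i+K}\Big|\le C(n,F,M,\Lip g)\,|\Om|^{2/(n+1)} .
\]
\end{corollary}

\subsection{Sets of finite perimeter}\label{sec finite}
The deficit $\delta^+_F$ measures how fast $\F(\Om)-n|\Om|$ can be decreased by moving the boundary outwards at bounded speed. This rate makes sense for every bounded set of finite perimeter:
\[
\sigma_F(\Om)=\liminf_{t\to0^+}\frac1{t|K|}\sup\Big\{\F(\Om)-\F(G)+n|G\setminus\Om|:\ \Om\subset G\subset\Om+t(K-K)\Big\}.
\]

\begin{theorem}\label{thm general}
Let $F$ be a convex integrand, and let $\Om$ be a bounded set of finite perimeter with $\sigma=\sigma_F(\Om)<\infty$. Then there are $L\ge0$ and $x_1,\dots,x_L$ such that
\[
\int_{\R^{n+1}}\Big|1_\Om-\sum_{i=1}^L1_{x_i+K}\Big|+\big|\F(\Om)-L\,\F(K)\big|\le C(n)\Big\{\big(\F(\Om)-(n+1)|\Om|\big)^++|K|\big(\sigma+\sigma^{1+1/n}\big)\Big\}.
\]
\end{theorem}

Theorem \ref{thm main} follows, because $\sigma_F\le\delta_F^+$ for Lipschitz sets (Proposition \ref{prop slope}). We do not know whether Theorem \ref{thm main} holds for every set of finite perimeter satisfying \eqref{def H} on its reduced boundary. In particular, \cite{San} admits certain singular sets of bounded mean curvature which Corollary \ref{cor compact} does not cover.

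\section{Basic facts on convex integrands}\label{sec basic}
We refer to \cite{Sch} and \cite[Section 2]{DMMN} for the following facts. Let $F_*$ be the gauge of $K$, so that $K=\{F_*<1\}$. Then $\pa F(\nu)=\{N\in\overline K:N\cdot\nu=F(\nu)\}$, and
\[
x\cdot\xi\le F_*(x)F(\xi),\qquad F(\na F_*)=1\ \text{ a.e.},\qquad\int_K\omega(F_*)=(n+1)|K|\int_0^1\omega(t)\,t^n\,dt
\]
for every bounded Borel function $\omega$. A Lipschitz function $w$ on a ball with $F(\na w)\le1$ a.e.\ satisfies $w(x)-w(y)\le F_*(x-y)$. The model potentials are
\[
\vphi_z(x)=\frac{F_*(x-z)^2-1}2,\qquad z\in\R^{n+1}.
\]
If $F$ is elliptic, then $F_*(\na F)=1$, $\na^2F(\xi)\xi=0$, and $\na\vphi_0$ is the inverse of $\na(F^2/2)$. Moreover, a regular sublevel set $\{v<c\}$ of a smooth function has $F$-mean curvature $\Div(\na F(\na v))$. Every convex integrand can be approximated from above by elliptic ones, uniformly on $\Sph^n$.

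Theorems \ref{thm main} and \ref{thm general} are affinely invariant. Translating $K$ by $b$ adds $b\cdot\nu$ to $F$ and $b$ to $N$, and by the divergence theorem this changes neither $\F$ nor \eqref{def H}. Applying an invertible linear map $T$ to $K$, $\Om$ and $N$ preserves $H$, and multiplies volumes and the measures $F(\pm\nu)\Hm^n$ by $|\det T|$. By John's theorem we may thus assume $B_1\subset K\subset B_{n+1}$. To leave room for approximation, we call $F$ {\it round} if
\[
B_1\subset K\subset B_{n+2}.
\]
In this case $|\xi|\le F(\xi)\le(n+2)|\xi|$ and $F_*$ is $1$-Lipschitz. The round integrands form a compact family.

\begin{lemma}\label{lemma closure}
Let $F_h\to F$ be convex integrands, and let $|\Om_h\Delta\Om|\to0$ with $|\Om|<\infty$. Suppose that $1_{\Om_h}$ is within $L^1$-distance $c_h$ of a finite sum of indicators of translates of the Wulff shape of $F_h$, and that $c=\liminf c_h<\infty$. Then $1_\Om$ is within $L^1$-distance $c$ of a finite sum of indicators of translates of $K$.
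\end{lemma}

\begin{proof}
Along a subsequence, $c_h\to c$, the number of translates is constant, and each center converges or tends to infinity. Keep the limits of the convergent centers and apply Fatou's lemma.
\end{proof}

\section{A linear estimate in Minkowski's problem}
The surface area measure $S_M$ of a convex body $M\subset\R^d$ is the image of $\Hm^{d-1}\llcorner\pa M$ under the Gauss map. We write $\|\cdot\|$ for the total variation of a measure. In this section $d\ge3$, and constants depend on $d$ and $R$ only.

\begin{theorem}\label{thm mink}
Let $M_0,M_1\subset\R^d$ be convex bodies, each containing a ball of radius $1/R$ and contained in a ball of radius $R$. Then
\[
\min_{x\in\R^d}|M_0\Delta(x+M_1)|\le C\,\|S_{M_0}-S_{M_1}\|.
\]
\end{theorem}

H\"older estimates in terms of weaker distances between the measures are known; see \cite{BMR} and the references there. We first treat the linearized problem. The use of a Neumann problem and Reilly's formula in step one comes from Kolesnikov and Milman \cite{KM}; see also \cite[Section 6]{SvH}.

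\begin{lemma}\label{lemma linear}
Let $M$ be a body as in Theorem \ref{thm mink}, with smooth boundary $\Sigma$ and positive definite second fundamental form $\II$. Set $\LL z=\Div^\Sigma(\II^{-1}\na^\Sigma z)+(\tr\II)\,z$, and let $\Pi$ be the orthogonal projection of $L^2(\Sigma)$ onto $\{c\cdot\nu:c\in\R^d\}$. Then
\[
\|z-\Pi z\|_{L^1(\Sigma)}\le C\,\|\LL z\|_{L^1(\Sigma)}\qquad\forall z\in C^2(\Sigma).
\]
\end{lemma}

\begin{proof}
Choose the origin so that $h=x\cdot\nu\in[1/R,2R]$. Since $\LL z=\Div^\Sigma(\II^{-1}\na^\Sigma z+z\nu)$, we have $\LL(c\cdot\nu)=\Div^\Sigma c=0$ and $\LL h=\Div^\Sigma x=d-1$. The integral $\int_\Sigma|c\cdot\nu|$ equals $2|c|$ times the area of a projection of $M$. Hence $\int_\Sigma(c\cdot\nu)^2\ge|c|^2/C$, and $\|\Pi z\|_\infty\le C\|z\|_1$.

\step{one} Let $z$ be smooth with $\int_\Sigma z=0$, and let $\psi$ be harmonic in $M$ with $\pa_\nu\psi=z$. By Reilly's formula \cite{Rei} and by completing the square,
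\[
-\int_M|\na^2\psi|^2=\int_\Sigma(\tr\II)z^2-2\na^\Sigma z\cdot\na^\Sigma\psi+\II[\na^\Sigma\psi,\na^\Sigma\psi]\ge\int_\Sigma z\,\LL z.
\]
Let $p=2(d-1)/(d-2)>2$. As $M$ is uniformly bi-Lipschitz to a ball, the trace and Poincar\'e inequalities give $\|\na\psi-c\|_{L^p(\Sigma)}\le C\|\na^2\psi\|_{L^2(M)}$ for some $c\in\R^d$. Taking normal components, we get
\begin{equation}\label{gap}
\|z-\Pi z\|_p^2\le-C\int_\Sigma z\,\LL z\qquad\text{if }\int_\Sigma z=0.
\end{equation}
For every smooth $w$ we have
\begin{equation}\label{ground}
h\,\LL(hw)=\Div^\Sigma(h^2\II^{-1}\na^\Sigma w)+(d-1)hw .
\end{equation}
Applying \eqref{gap} to $z=h\,(w-\int hw/\int h)$, we find the Sobolev inequality
\begin{equation}\label{sob}
\|w\|_p^2\le C\int_\Sigma h^2\,\II^{-1}[\na^\Sigma w,\na^\Sigma w]+C\|w\|_2^2,
\end{equation}
which extends to Lipschitz functions by density.

\step{two} If $\LL y=0$, then $(d-1)\int y=\int h\LL y=0$, so $y=\Pi y$ by \eqref{gap}. Since $\LL$ is elliptic and self-adjoint, for each smooth $k$ with $\Pi k=0$ we can solve $\LL y=k$, $\Pi y=0$. We claim that $\|y\|_\infty\le C$ if $\|k\|_\infty\le1$.

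Write $y=y_0+th$ with $\int y_0=0$. From $(d-1)\int y=\int hk$ we get $|t|\le C$, and so $|\LL y_0|\le C$. As $\int y_0\LL y_0=\int(y_0-\Pi y_0)\LL y_0$, \eqref{gap} gives $\|y_0-\Pi y_0\|_2\le C$. Since $\Pi y_0=-t\,\Pi h$, it follows that $\|y\|_2\le C$. Now put $w=y/h$ and $v=\max\{|w|,1\}$. For $q\ge1$, multiply \eqref{ground} by $\operatorname{sgn}(w)(v^{2q-1}-1)$ and integrate to obtain
\[
\int_\Sigma h^2\,\II^{-1}[\na^\Sigma v^q,\na^\Sigma v^q]\le Cq\int_\Sigma v^{2q}.
\]
By \eqref{sob}, $\|v\|_{pq}\le(Cq)^{1/(2q)}\|v\|_{2q}$. Moser's iteration, with $q=(p/2)^j$, proves the claim.

Finally, for smooth $b$ with $|b|\le1$, take $k=b-\Pi b$. Then
\[
\int_\Sigma(z-\Pi z)\,b=\int_\Sigma z\,k=\int_\Sigma y\,\LL z\le C\|\LL z\|_1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm mink}]
The measures $S_i=S_{M_i}$ satisfy
\begin{equation}\label{proj}
1/C\le\int_{\Sph^{d-1}}|c\cdot\nu|\,dS(\nu)\le C\qquad\forall c\in\Sph^{d-1}.
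\end{equation}
Conversely, suppose that $S_M$ satisfies \eqref{proj}. Then the hyperplane projections of the John ellipsoid of $M$ have area comparable to $1$. The same is therefore true of its semiaxes, and of the inradius and circumradius of $M$.

Convolution with a smooth positive zonal approximate identity keeps the barycenters of the $S_i$ at the origin and does not increase $\|S_0-S_1\|$. The smoothed measures are surface area measures, and the corresponding bodies converge to the $M_i$ up to translations, by \eqref{proj}, compactness, and uniqueness in Minkowski's problem \cite[Chapter 8]{Sch}. So we may assume that $S_0$ and $S_1$ have smooth positive densities.

A smooth positive density with barycenter zero is the surface area measure of a smooth body with $\II>0$, unique up to translations \cite{CY}. Let $M_t$ be the body corresponding to $(1-t)S_0+tS_1$, translated so that its support function $h_t$ is orthogonal to linear functions on $\Sph^{d-1}$. By \eqref{proj}, Lemma \ref{lemma linear} applies to all the $M_t$ with one constant. The boundary of $M_t$ is parametrized by $\nu\mapsto h_t\nu+\na^{\Sph}h_t$. A variation $\dot h$ of the support function thus moves it with velocity $z\nu+\II^{-1}\na^\Sigma z$, where $z=\dot h\circ\nu$, and changes the area element by $\LL z\,d\Hm^{d-1}$. We saw that the kernel and cokernel of $\LL$ consist of the functions $c\cdot\nu$. By the implicit function theorem, $t\mapsto h_t$ is a $C^1$ curve in $C^{2,\alpha}$, and $z_t=\dot h_t\circ\nu$ satisfies
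\[
\int_{\pa M_t}|\LL z_t|=\|S_1-S_0\|.
\]
Write $\Pi z_t=c(t)\cdot\nu$. The bodies $M_t-\int_0^tc$ move with normal velocity $z_t-\Pi z_t$. Their boundaries sweep the symmetric difference of the first and the last one. By the area formula and Lemma \ref{lemma linear}, its volume is at most $\int_0^1\|z_t-\Pi z_t\|_1\,dt\le C\|S_1-S_0\|$.
\end{proof}

\section{Proof of the main theorem in the smooth case}\label{sec smooth}
In this section $F$ is round and elliptic, $\Om$ is a bounded open set with smooth boundary, and $H=H^F_\Om$. The constants $C$ and $c$, and those implicit in $O(\cdot)$, depend on $n$ only. We set
\[
\mu=F(\nu)\,\Hm^n\llcorner\pa\Om,\qquad D=\int(n-H)^+d\mu,\qquad\e=\big(\F(\Om)-(n+1)|\Om|\big)^++D+D^{1+1/n}.
\]

\begin{proposition}\label{prop smooth}
There are $L\ge0$ and $x_1,\dots,x_L$ such that
\[
\int_{\R^{n+1}}\Big|1_\Om-\sum_{i=1}^L1_{x_i+K}\Big|+\big|\F(\Om)-(n+1)|\Om|\big|\le C\e .
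\]
\end{proposition}

Section \ref{sec potential} introduces the potential, and Section \ref{sec eikonal} proves the eikonal estimate. In Section \ref{sec centers} we locate the bubbles by compactness, and in Section \ref{sec linear} we prove the linear estimate in one bubble. Section \ref{sec assembly} puts these local results together.

\subsection{A torsion potential with bounded flux}\label{sec potential}
Fix a smooth concave function $a_0$ on $[0,\infty)$ with $a_0(s)=s$ on $[0,2]$ and $a_0=3$ on $[4,\infty)$. For $\theta\in(0,1)$ put
\[
a(s)=(1-\theta)a_0(s)+\theta s,\qquad\Phi(\xi)=\int_0^{F(\xi)}a .
\]
Then $a(s)=s$ on $[0,2]$, $a(s)\le\min\{s,3+\theta s\}$, and $\theta\,\na^2(F^2/2)\le\na^2\Phi\le\na^2(F^2/2)$. Fix also a smooth non-decreasing $\beta$ with $\beta=0$ on $(-\infty,-2]$ and $\beta=1$ on $[-1,\infty)$. Let $u\in H^1_0(\Om)$ minimize the convex functional $\int_\Om\big(\Phi(\na u)+(n+1)\int_0^u\beta\big)$, and write
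\[
s=F(\na u),\qquad f=a(s),\qquad V=\na\Phi(\na u)=f\,\na F(\na u).
\]
Then
\begin{equation}\label{pde}
\Div V=(n+1)\beta(u)\ \text{ in }\Om,\qquad F_*(V)=f,\qquad V\cdot\na u=fs .
\end{equation}
This equation has a comparison principle, since $\na\Phi$ is strictly monotone and $\beta$ is non-decreasing. In particular $-2\le u\le0$. The equation is uniformly elliptic, so $u\in C^{1,\alpha}(\overline\Om)$ by \cite[Theorem 1]{Lie}, $u\in H^2_{\rm loc}(\Om)$ by difference quotients, and $u$ is smooth on $\overline\Om\cap\{\na u\ne0\}$ by Schauder theory. We use these facts only qualitatively.

If $z+\rho K\subset\Om$ and $\rho\le1$, then $(F_*(x-z)^2-\rho^2)/2$ solves the same equation in $z+\rho K$, and so lies above $u$ there. Hence $u<0$ in $\Om$ and $\pa_\nu u>0$ on $\pa\Om$. Thus $u$ is smooth near $\pa\Om$, and $u\in H^2(\Om)$.

\begin{lemma}\label{lemma barrier}
One can choose $\theta$, depending on $F$ and $\Om$, so that $f\le5$ on $\pa\Om$.
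\end{lemma}

\begin{proof}
Let $\gamma$ be the anisotropic signed distance function of $\Om$. It is negative in $\Om$, and near $\pa\Om$ it is smooth with $F(\na\gamma)=1$; see \cite[Section 3.1]{DMMN}. On the collar $\{-\tau<\gamma<0\}$ let $b=\psi(\gamma)$, where $\psi(0)=0$ and $a(\psi'(t))=5+t/\tau$. If $\tau\in(0,1)$ is small, independently of $\theta$, then
\[
\Div\na\Phi(\na b)=\frac1\tau+\Big(5+\frac\gamma\tau\Big)\Div\na F(\na\gamma)\ge n+1 .
\]
Take $\theta=\tau/2$. From $a(\psi')\ge4$ we get $\psi'\ge1/\theta$, so $\psi(-\tau)\le-2$. By comparison, $b\le u$ in the collar. Hence $s\le\psi'(0)$ on $\pa\Om$, that is, $f\le5$.
\end{proof}

We fix this $\theta$. No constant below depends on it.

\subsection{The eikonal estimate}\label{sec eikonal}
The model potentials satisfy $F(\na\vphi_z)^2=1+2\vphi_z$. We measure the failure of this equation by
\[
e=|fs-1-2u|\ \text{ in }\Om,\qquad e=0\ \text{ outside }\Om .
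\]

\begin{proposition}\label{prop eikonal}
We have $f\le5$ in $\Om$, and $\int e+\big|\F(\Om)-(n+1)|\Om|\big|\le C\e$.
\end{proposition}

\begin{proof}
{\it Step one}: We derive a weighted Reilly identity. Let
\[
P=\int_0^st\,a'(t)\,dt+\int_u^0\beta,\qquad Y=\na V[V]-\beta(u)V .
\]
Then $P\in H^1(\Om)\cap C(\overline\Om)$ and $P\ge\frac12\min\{s,2\}^2+\min\{-u,1\}$, with equality where $s\le2$ and $u\ge-1$. Where $\na u\ne0$, set $N=\na F(\na u)$ and $A=\na^2\Phi(\na u)$. Since $A\na u=sa'(s)N$ and $\na V=A\na^2u$, we have
\[
\na P=sa'(s)\na^2u\,N-\beta(u)\na u,\qquad Y=\frac f{sa'(s)}\,A\na P .
\]
Almost everywhere on $\{\na u=0\}$, all of $V$, $\na V$, $Y$ and $\na P$ vanish. Therefore, a.e.\ in $\Om$,
\begin{equation}\label{YP}
Y\cdot\na u=V\cdot\na P,\qquad Y\cdot\na P\ge0,\quad\text{with equality only if }\na P=0.
\end{equation}
As $V\in H^1$ and $\Div V$ is Lipschitz, mollification gives $\Div(\na V[V])=\tr((\na V)^2)+V\cdot\na\Div V$ in distributions. Hence
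\[
\Div Y=\Big(\tr((\na V)^2)-\frac{(\tr\na V)^2}{n+1}\Big)+n\beta'(u)fs\in L^1(\Om).
\]
This is non-negative, because $A\na^2u$ is similar to a symmetric matrix. On $\pa\Om$ we have $\nu\cdot\na N[N]=0$ and $n+1=\Div V=N\cdot\na f+fH$, so
\[
Y\cdot\nu=(N\cdot\na f-1)\,fF(\nu)=\big(nf(1-f)+f^2(n-H)\big)F(\nu).
\]
Call $\psi$ {\it admissible} if it is smooth and non-decreasing with $0\le\psi\le1$. For such $\psi$,
\[
Q_\psi=\Div(\psi(P)Y)=\psi(P)\Div Y+\psi'(P)\,Y\cdot\na P\ge0,\qquad\int_\Om Q_\psi=\int_{\pa\Om}\psi(P)\,Y\cdot\nu .
\]
Choose $\psi$ to vanish up to $\max_{\pa\Om}P$, with $\psi'>0$ beyond this value. By \eqref{YP}, $P\le\max_{\pa\Om}P$ in $\Om$. Thus $s\le\max_{\pa\Om}s$, and $f\le5$ in $\Om$. For a general admissible $\psi$, Lemma \ref{lemma barrier} gives
\begin{equation}\label{reilly}
\int_\Om Q_\psi+n\int\psi(P)\,f(f-1)\,d\mu\le25D .
\end{equation}

Next let $\Psi\ge0$ satisfy $\Psi'=\psi_1-\psi_2$ with $\psi_1,\psi_2$ admissible. By \eqref{YP}, the field $(3+u)\Psi(P)V-(3u+u^2/2)\Psi'(P)Y$ has divergence
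\[
\big(fs+(n+1)(3+u)\beta(u)\big)\Psi(P)-(3u+u^2/2)(Q_{\psi_1}-Q_{\psi_2}).
\]
Since $3+u\ge1$ and $-4\le3u+u^2/2\le0$, integration yields
\begin{equation}\label{bulk}
\int_\Om\big(fs+\beta(u)\big)\Psi(P)\le3\int f\,\Psi(P)\,d\mu+4\int_\Om Q_{\psi_2}.
\end{equation}

\step{two} We estimate $P$ from above. Let $\psi_1$ be admissible, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[\frac12+\kappa,\infty)$. We shall always let $\kappa\to0$. On $\pa\Om$, $P>\frac12$ if and only if $f>1$. So \eqref{reilly} gives
\begin{equation}\label{fplus}
\int f\,(f-1)^+d\mu\le CD .
\end{equation}
Take $\psi_2=\psi_1(\cdot-1)$ and $\Psi(t)=\int_{-\infty}^t(\psi_1-\psi_2)$. Then $\int Q_{\psi_2}\le25D$, and $\Psi$ converges uniformly to $\Psi_+(t)=\min\{(t-\frac12)^+,1\}$. As $\Psi_+(P)\le2(f-1)^+$ on $\pa\Om$, \eqref{bulk} and \eqref{fplus} imply
\begin{equation}\label{Pplus}
\int_\Om\big(fs+\beta(u)\big)\Psi_+(P)\le CD .
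\end{equation}
On $\{-1<u<-\frac34\}$ we have $\Psi_+(P)\ge\frac14$, $\beta(u)=1$ and $|\na u|\le s\le1+fs$. So the integral of $|\na u|$ over this set is at most $CD$, and the Sobolev inequality gives
\begin{equation}\label{core}
|\{u\le-1\}|\le CD^{1+1/n}.
\end{equation}

\step{three} We estimate $P$ from below. By \eqref{pde}, $\int f\,d\mu=(n+1)\int_\Om\beta(u)$. By \eqref{core},
\[
\int(1-f)\,d\mu=\F(\Om)-(n+1)|\Om|+O(D^{1+1/n}).
\]
Together with \eqref{fplus}, this shows that $\int|1-f|\,d\mu+|\F(\Om)-(n+1)|\Om||\le C\e$. Now take $\psi_2=1$ and $\Psi(t)=\int_t^\infty(1-\psi_1)$, which converges to $(\frac12-t)^+$. By \eqref{reilly}, $\int Q_{\psi_2}\le C\e$. Also $(\frac12-P)^+\le(1-f)^+$ on $\pa\Om$. Combining \eqref{bulk} with \eqref{Pplus} and \eqref{core}, we obtain
\[
\int_\Om(1+fs)\min\big\{|P-\tfrac12|,1\big\}\le C\e .
\]
Where $s\le2$ and $u\ge-1$ we have $e=2|P-\frac12|\le5$. Elsewhere $P\ge1$ and $e\le fs+3$. Hence $\int e\le C\e$.
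\end{proof}

From now on $u$, $V$, $s$ and $f$ are set equal to zero outside $\Om$, and
\[
r=\sqrt{(1+2u)^+},\qquad\text{so that}\quad\Om=\{r<1\}.
\]
If $s\le2$ then $f=s$. If $s>2$ then $2<f\le s\le e$. If $u<-1$ then $e\ge1$. Consequently, in $\Om$,
\begin{equation}\label{pointwise}
|f^2-1-2u|\le e,\qquad|f^2-r^2|\le e,\qquad|V\cdot\na u-r^2|\le e,\qquad s\le\min\{2,r+\sqrt e\}+e .
\end{equation}
Moreover, for every Lipschitz function $\zeta$ vanishing outside $\Om$,
\begin{equation}\label{weak}
\Big|\int V\cdot\na\zeta+(n+1)\zeta\Big|\le(n+1)\int|\zeta|\,e .
\end{equation}

We record two consequences. Let $\omega$ be smooth on $[0,1]$ and constant near $0$, with $\int_0^1\omega(t)t^ndt=0$. The function $\chi_\omega(t)=t^{-n-1}\int_0^t\omega(\tau)\tau^nd\tau$ is constant near $0$, vanishes at $1$, and solves $t\chi_\omega'+(n+1)\chi_\omega=\omega$. So $\zeta=\chi_\omega(r)$ may be used in \eqref{weak}, and by \eqref{pointwise}
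\begin{equation}\label{volume}
\big|V\cdot\na\zeta+(n+1)\zeta-\omega(r)\big|\le C(\omega)\,e\qquad\text{in }\Om.
\end{equation}
Next let $u_\ell(x)$ be the average of $u$ on $B_\ell(x)$, and let $e_\ell(x)$ be the average of $e(x+ty)$ over $(t,y)\in(0,1)\times B_\ell$. Since $|\na u|\le2+e$,
\begin{equation}\label{mollify}
|u-u_\ell|\le2\ell+\ell e_\ell,\qquad\int_Ee_\ell\le\int_{E+B_\ell}e\quad\text{for every Borel set }E.
\end{equation}

\subsection{Locating the bubbles}\label{sec centers}
We call $z$ an {\it $\eta$-center} if $\int_{z+K}\big(|u-\vphi_z|+e\big)\le\eta$. Set $R_0=2(n+2)$ and $\ell_0=1/200$.

\begin{proposition}\label{prop centers}
For every $\eta>0$ there is $\eta_0=\eta_0(n,\eta)>0$ with the following property. If $\int_{B_{R_0}(y)}e\le\eta_0$ and $u_{\ell_0}(y)\le-9/20$, then there is an $\eta$-center $z$ with $F_*(y-z)<1/3$.
\end{proposition}

\begin{proof}
Suppose not. Then there are counterexamples $F^j,\Om^j,u^j,V^j$ with $y=0$ and $\int_{B_{R_0}}e^j\to0$.

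\step{one} We pass to the limit. By \eqref{pointwise}, along a subsequence, $F^j\to F$, $u^j\to u$ in $L^1(B_{R_0})$, and $V^j\to V$ weakly-$*$ in $L^\infty$. In this proof $F$, $K$, $u$ and $V$ refer to the limit. Again by \eqref{pointwise}, $u\ge-1/2$, and with $r=\sqrt{1+2u}$ we have, by convexity,
\[
F(\na u)\le r,\qquad F_*(V)\le r .
\]
In particular $r(x)-r(x')\le F_*(x-x')$ in $B_{R_0}$. Hence $r(0)\le10^{-1/2}+\ell_0<0.33$.

Test \eqref{weak} with $\chi(u^j)\zeta$, where $\zeta\in C^1_c(B_{R_0})$ and $\chi\in C^1(\R)$ vanishes near $0$. In the limit,
\[
\int\chi(u)\,V\cdot\na\zeta+\big(\chi'(u)r^2+(n+1)\chi(u)\big)\zeta=0 .
\]
If $\zeta$ is supported in the open set $\{u<0\}$, we may take $\chi=1$, or $\chi(t)=t$, on the values of $u$ over the support of $\zeta$. This gives $\Div V=n+1$ and $V\cdot\na u=r^2$ in $\{u<0\}$. Therefore
\[
V\cdot\na r=r,\qquad\Div(r^{-n-1}V)=0\qquad\text{in }\{0<r<1\}.
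\]

\step{two} We find a zero of $r$. Let $k(x)=r(x)+0.99\,F_*(-x)$. As $k(0)<0.33$, the function $k$ attains its minimum over $B_{R_0}$, and every minimum point satisfies $F_*(-x)<1/3$ and $r(x)<1$. Suppose that $r>0$ at all of these points. For $t$ slightly larger than $\min k$, the set $\{k\le t\}$ is then a compact subset of $\{0<r<1\}$, and
\[
0=-\int r^{-n-1}V\cdot\na(t-k)^+=\int_{\{k<t\}}r^{-n-1}V\cdot\na k\ge0.01\int_{\{k<t\}}r^{-n}>0 .
\]
This is absurd. So there is $z$ with $r(z)=0$ and $F_*(-z)<1/3$.

\step{three} Put $\rho=F_*(\cdot-z)$. Then $r\le\rho$, so $z+K\subset\{u<0\}$. Testing $\Div V=n+1$ with $(1-\rho)^+$, we get
\[
\frac{n+1}{n+2}|K|=(n+1)\int_{z+K}(1-\rho)=\int_{z+K}V\cdot\na\rho\le\int_{z+K}r\le\int_{z+K}\rho=\frac{n+1}{n+2}|K| .
\]
Thus $u=\vphi_z$ on $z+K$. For large $j$, the point $z$ is then an $\eta$-center for $u^j$ with $F^j_*(-z)<1/3$, a contradiction.
\end{proof}

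\subsection{The linear estimate in one bubble}\label{sec linear}
We first rule out thin downward spikes of $u$, by the method of sliding paraboloids; compare \cite{Sav}.

\begin{lemma}\label{lemma density}
If $0<\ell\le1$ and $u(y)\le-\ell$, then $|\{u\le u(y)+\ell/2\}\cap B_{C\ell}(y)|\ge c\,\ell^{n+1}$.
\end{lemma}

\begin{proof}
The Legendre transform $\Phi^*$ is non-negative and coercive, equals $F_*^2/2$ on $K$, and satisfies $\na\Phi^*=(\na\Phi)^{-1}$. For $x_0\in y+\ell\overline K$, let $x$ minimize $u(x)+\ell\,\Phi^*((x_0-x)/\ell)$ over $\R^{n+1}$. Comparing with $y$, we find $u(x)\le u(y)+\ell/2<0$. So $x\in\Om$, $x_0=x+\ell V(x)$, and $|x-y|<C\ell$. If $\na u(x)=0$, then $x=x_0$. Otherwise $\ell\na^2u+A^{-1}\ge0$ at $x$. Then $\Id+\ell\na V$ has non-negative eigenvalues and trace at most $2(n+1)$, so its determinant lies in $[0,2^{n+1}]$. By the area formula, the compact set of all these minimum points has measure at least $2^{-n-1}|\ell K|$.
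\end{proof}

\begin{proposition}\label{prop linear}
There is $\eta=\eta(n)>0$ such that for every $\eta$-center $z$ there is $z'$ with
\[
|z'-z|\le\frac1{40},\qquad\int_{z'+K/2}|u-\vphi_{z'}|\le C\int_{z+K}e .
\]
\end{proposition}

\begin{proof}
Assume $z=0$, and set $\vphi=\vphi_0$, $\e_1=\int_Ke$ and $K'=\frac78\overline K$. We write $o(1)$ for quantities that tend to zero with $\eta$, at a rate depending on $n$ only. Note that $K'+B_{1/8}\subset K$, and that $\vphi$ is $1$-Lipschitz on $K$.

\step{one} We claim that, for some $\tilde e\ge0$,
\begin{equation}\label{close}
\vphi-o(1)\le u\le\vphi+o(1)+\tilde e\quad\text{on }K',\qquad\int_{K'}\tilde e\le\e_1 .
\end{equation}
Take $\ell=\eta^{1/(n+2)}$. Then $|u_\ell-\vphi|\le C\ell$ on $K'$, and the upper bound follows from \eqref{mollify} with $\tilde e=e_\ell$. For the lower bound, let $y\in K'$ and $u(y)=\vphi(y)-b$ with $0<b\le2$. Apply Lemma \ref{lemma density} at a scale which is a small dimensional multiple of $b$. It shows that $\vphi-u\ge b/2$ on a subset of $K$ of measure at least $c\,b^{n+1}$. So $b^{n+2}\le C\eta$.

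\step{two} We introduce the contact set. Let $\bar u$ be the convex envelope of $u$ on $K'$. By \eqref{close}, $\bar u\ge\vphi-o(1)$ on $K'$. By Jensen's inequality, $\bar u\le u_\ell\le\vphi+o(1)$ on $\frac45K$. In particular $|\na\bar u|\le C$ on $\frac23K$. Let
\[
\Gamma=\big\{x\in\tfrac78K:\ \bar u(x)=u(x),\ 0<f(x)<\tfrac34\big\}\subset\Om .
\]
Near each point of $\Gamma$ the function $u$ is smooth. On $\Gamma$ we have $\na\bar u=\na u=\na\vphi\circ V$ and $\na^2u\ge0$. So $\na V$ has non-negative eigenvalues there, and trace at most $n+1$. Hence $0\le\det\na V\le1$ on $\Gamma$.

We show that $V(\Gamma)=\frac34K\setminus\{0\}$. Given $v$ in the latter set, let $\xi=\na\vphi(v)$, and let $x$ minimize $u(x)-\xi\cdot x$ on $K'$. The affine function $u(x)+\xi\cdot(\,\cdot-x)$ lies below $\bar u$. Thus $\bar u(x)=u(x)$ and, since $\xi\cdot x\le F_*(v)F_*(x)$,
\[
u(x)\le\bar u(v)+\xi\cdot(x-v)\le\vphi(x)-\tfrac12\big(F_*(x)-F_*(v)\big)^2+o(1).
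\]
By \eqref{close}, $F_*(x)\le\frac34+o(1)$ and $u(x)<0$. So $x$ is interior to $K'\cap\Om$ and $\na u(x)=\xi$. This means that $x\in\Gamma$ and $V(x)=v$.

By the area formula,
\[
\lambda=V_\#(1_\Gamma\,dx)-1_{3K/4}\,dx
\]
is therefore a non-negative measure. The rest of the proof compares $u-\vphi_{z'}$ with the quantity
\[
X=\big|\tfrac23K\setminus\Gamma\big|+\lambda\big(\tfrac23K\big).
\]

\step{three} We find $z'$ with $|z'|=o(1)$ such that, setting $U=z'+K/2$ and $w=u-\vphi_{z'}$,
\begin{equation}\label{first}
\int_U|w|\le C(X+\e_1).
\end{equation}
By \eqref{pointwise}, $|f-r|\le2e$ at the points of $\Om$ where $\max\{f,r\}\ge\frac12$. By Fubini's theorem we can choose $\tau\in(0.55,0.6)$ with $|\Gamma\cap(\{f<\tau\}\Delta\{r<\tau\})|\le40\e_1$. Let $t=(\tau^2-1)/2$ and $E=\{x\in K':\bar u<t\}$. Then $E\subset\frac23K$ and $E\cap\Gamma=\Gamma\cap\{r<\tau\}$, while $\Gamma\cap\{f<\tau\}=\Gamma\cap V^{-1}(\tau K)$. Since $\na\bar u=\na\vphi\circ V$ on $\Gamma$,
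\begin{equation}\label{MA}
\big\|(\na\bar u)_\#(1_E\,dx)-(\na\vphi)_\#(1_{\tau K}\,dx)\big\|\le|E\setminus\Gamma|+40\e_1+\lambda(\tau K)\le X+40\e_1 .
\end{equation}
Consider the convex bodies in $\R^{n+2}$
\[
M_0=\{(x,y):x\in K',\ \bar u(x)\le y\le t\},\qquad M_1=\{(x,y):\vphi(x)\le y\le t\}.
\]
They satisfy the hypotheses of Theorem \ref{thm mink} with $R=R(n)$, and $|M_0\Delta M_1|=o(1)$. The measure $S_{M_0}$ has an atom of mass $|E|$ at the north pole. Its remaining part is the image of $\sqrt{1+|\xi|^2}\,(\na\bar u)_\#(1_E\,dx)$ under $\xi\mapsto(\xi,-1)/\sqrt{1+|\xi|^2}$. The same description holds for $M_1$. As the gradients are bounded, \eqref{MA} gives $\|S_{M_0}-S_{M_1}\|\le C(X+\e_1)$.

Let $(z',y')$ minimize $|M_0\Delta((z',y')+M_1)|$. The minimum is $o(1)$, so $|(z',y')|=o(1)$. By Theorem \ref{thm mink}, it is also at most $C(X+\e_1)$. Over each $x\in U$ the vertical sections of the two bodies overlap, and their symmetric difference has length $|\bar u-\vphi_{z'}-y'|+|y'|$. Hence $\int_U|\bar u-\vphi_{z'}|\le C(X+\e_1)$. Finally $U\subset\frac23K$, $u=\bar u$ on $\Gamma$, and $|u-\bar u|\le2$. This proves \eqref{first}.

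\step{four} We show that
\begin{equation}\label{second}
X\le C\e_1+C\int_Uw^2 .
\end{equation}
Fix smooth non-increasing functions $\omega_1,\omega_2$ on $[0,1]$ with $\int_0^1(\omega_1-\omega_2)t^ndt=0$. We require that $\omega_1=1$ on $[0,0.7]$ and $\omega_1=0$ on $[\frac34,1]$, and that $\omega_2$ is constant on $[0,\frac14]$ and vanishes on $[\frac25,1]$. By \eqref{close}, $|\frac23K\cap\{r>0.7\}|\le C\e_1$. By \eqref{pointwise}, $|\omega_1(f)-\omega_1(r)|\le Ce$ on $\Gamma$. Hence
\[
X\le\int_{K'\setminus\Gamma}\omega_1(r)+\int\omega_1(F_*)\,d\lambda+C\e_1\le\int_{K'}\omega_1(r)-\int_K\omega_1(F_*)+C\e_1 .
\]
For $\omega=\omega_1-\omega_2$, the function $\chi_\omega$ vanishes on $[\frac34,1]$. Since $r>\frac34$ on $\pa K'$, we may test \eqref{weak} with $\chi_\omega(r)1_{K'}$. By \eqref{volume}, this lets us replace $\omega_1$ by $\omega_2$ in the last expression, at the cost of $C\e_1$.

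Write $\omega_2(r)=\Theta(u)$, where $\Theta$ is smooth and non-increasing. By \eqref{close}, $\Theta(u)=0$ on $K'\setminus U$. So, by Taylor's formula,
\begin{equation}\label{taylor}
X\le\int_U\big(\Theta(u)-\Theta(\vphi_{z'})\big)+C\e_1\le\int_U\Theta'(\vphi_{z'})\,w+C\int_Uw^2+C\e_1 .
\end{equation}
Now test \eqref{weak} with $\Theta(\vphi_{z'})\min\{1,-4u\}$, which is supported in $U$. On $U$ the second factor equals $1$ unless $w>\frac18$. As $|V|\le C$ and $V\cdot\na u\le1+e$, we get
\[
\int_U\Theta'(\vphi_{z'})\,V\cdot\na\vphi_{z'}+(n+1)\Theta(\vphi_{z'})=O\Big(\e_1+\int_Uw^2\Big).
\]
The left-hand side vanishes if $V$ is replaced by $x-z'$. Moreover, with $\rho=F_*(\cdot-z')$,
\[
\big(V-(x-z')\big)\cdot\na\vphi_{z'}\le f\rho-\rho^2\le\frac{f^2-\rho^2}2\le w+\frac e2 .
\]
Since $\Theta'\le0$, it follows that $\int_U\Theta'(\vphi_{z'})w\le C\e_1+C\int_Uw^2$. With \eqref{taylor}, this gives \eqref{second}.

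\step{five} By \eqref{close}, $|w|\le\min\{2,o(1)+\tilde e\}$ on $U$. Thus $\int_Uw^2\le o(1)\int_U|w|+2\e_1$. For $\eta$ small, \eqref{first} and \eqref{second} now give $\int_U|w|\le C\e_1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop smooth}}\label{sec assembly}
Fix $\eta$ as in Proposition \ref{prop linear}, small enough that $z+K$ meets $\Om$ for every $\eta$-center $z$. Let $z_1,\dots,z_L$ be a maximal family of $\eta$-centers with mutual distances at least $1/10$, and let $x_i=z_i'$. The sets $z_i+K$ have bounded overlap. By Propositions \ref{prop eikonal} and \ref{prop linear},
\begin{equation}\label{sum}
\sum_{i=1}^L\int_{x_i+K/2}|u-\vphi_{x_i}|\le C\e .
\end{equation}

\step{one} We show that $L|K|\le|\Om|+C\e$. The $x_i$ have mutual distances at least $1/20$, so the sets $x_i+\rho_0K$ are disjoint for $\rho_0=1/(40(n+2))$. Fix $\omega\in C^\infty_c((0,\rho_0))$ with $\omega\ge0$ and $\int_0^1(\omega-1)t^ndt=0$. We apply \eqref{weak} and \eqref{volume} to $\omega-1$, and then use \eqref{sum}:
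\[
|\Om|+C\e\ge\int_\Om\omega(r)\ge\sum_{i=1}^L\int_{x_i+\rho_0K}\omega(r)\ge L\int_K\omega(F_*)-C\e=L|K|-C\e .
\]

\step{two} We show that
\begin{equation}\label{cover}
\Big|\{r<\tfrac14\}\setminus\bigcup_i(x_i+K/2)\Big|\le C\e .
\end{equation}
Outside a set of measure $C\e$, every point $y$ satisfies $e_{\ell_0}(y)\le1$ and $\int_{B_{R_0}(y)}e\le\eta_0$. If also $r(y)<\frac14$, then \eqref{mollify} gives $u_{\ell_0}(y)\le-\frac{15}{32}+3\ell_0<-\frac9{20}$. By Proposition \ref{prop centers} and the maximality of the family, $F_*(y-x_i)<\frac13+\frac1{10}+\frac1{40}<\frac12$ for some $i$.

\step{three} We show that $|\Om\setminus\bigcup_i(x_i+K)|\le C\e$. Let $\rho=\min\{1,F_*(\cdot-x_1),\dots,F_*(\cdot-x_L)\}$. Let $\chi$ be smooth and non-decreasing, equal to $0$ on $[0,\frac18]$ and to $1$ on $[\frac14,1]$. The function $\zeta=\chi(r)\,r^{-n-1}(\rho-r)^+$ is Lipschitz and vanishes outside $\Om$. On $\{\frac18<r<1\}$, by \eqref{pointwise},
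\[
V\cdot\na r=r+O(e),\qquad V\cdot\na\rho\le f\,1_{\{\rho<1\}}\le r\,1_{\{\rho<1\}}+Ce .
\]
Therefore, a.e.\ in $\Om$,
\[
V\cdot\na\zeta+(n+1)\zeta\le\chi'(r)\,r^{-n}(\rho-r)^+-\chi(r)\,r^{-n}1_{\{\rho=1\}}+Ce ,
\]
and \eqref{weak} gives
\[
\big|\{\tfrac14\le r<1\}\cap\{\rho=1\}\big|\le C\int_{\{1/8<r<1/4\}}(\rho-r)^++C\e .
\]
On $(x_i+K/2)\cap\{r>\frac18\}$ we have $(\rho-r)^+\le16|u-\vphi_{x_i}|$. So the last integral is at most $C\e$, by \eqref{sum} and \eqref{cover}. The set $\{r<\frac14\}\cap\{\rho=1\}$ is controlled by \eqref{cover}. This proves the claim.

By steps one and three,
\[
\int\Big|1_\Om-\sum_i1_{x_i+K}\Big|=2\,\Big|\Om\setminus\bigcup_i(x_i+K)\Big|+L|K|-|\Om|\le C\e .
\]
The bound on $\F(\Om)-(n+1)|\Om|$ is part of Proposition \ref{prop eikonal}.\qed

\section{Proof of Theorem \ref{thm main} and Theorem \ref{thm general}}
Since the constant in Proposition \ref{prop smooth} is dimensional, it remains to approximate $F$ and $\Om$ while controlling the one-sided deficit. We do this in Section \ref{sec approx} by a penalized minimization, in the spirit of \cite{ATW}. Section \ref{sec lip} compares the two deficits, and Section \ref{sec cor} proves the corollaries.

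\subsection{Smooth approximation}\label{sec approx}

\begin{proposition}\label{prop approx}
Let $B_1\subset K\subset B_{n+1}$, and let $\Om$ be a bounded set of finite perimeter with $|\Om|>0$ and $\sigma_F(\Om)<\infty$. Then there are round elliptic integrands $F_h\to F$ and bounded open smooth sets $\Om_h$ such that
\[
|\Om_h\Delta\Om|\to0,\qquad\F_h(\Om_h)\to\F(\Om),\qquad\limsup_{h\to\infty}\int_{\pa\Om_h}\big(n-H^{F_h}_{\Om_h}\big)^+F_h(\nu)\le C(n)\,\sigma_F(\Om).
\]
\end{proposition}

\begin{proof}
Fix $\sigma'>|K|\sigma_F(\Om)$. By a diagonal argument it suffices to obtain the last bound with $C\sigma'$ on the right. Let $d=\dist(\cdot,\Om)$ and $J(G)=\F(G)-n|G|$. There are arbitrarily small $t>0$ such that $t\F(\Om)\le\sigma'$ and
\[
J(G)\ge J(\Om)-\sigma't\qquad\text{whenever }\Om\subset G\subset\{d\le t\}.
\]
Fix such a $t<1$, and a round elliptic integrand $\tilde F$ with $F\le\tilde F\le(1+t^2)F$.

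\step{one} For $\Lambda\ge n+1$ and $b\in[0,t]$, let $m(b)$ be the minimum, over sets of finite volume and perimeter, of
\[
I_b(G)=\tilde\F(G)-n|G|+\sqrt t\,|G\setminus\Om|+\Lambda|\Om\setminus G|+\Lambda\int_G(d-b)^+ .
\]
Intersecting with a ball that contains $\{d\le2\}$ lowers $I_b$, so minimizers exist and lie in this ball. Also $m(b)\le I_b(\Om)\le J(\Om)+\sigma't$. As $\Lambda\to\infty$, with $b$ arbitrary, minimizers therefore subconverge in measure to sets $G_\infty$ with $\Om\subset G_\infty\subset\{d\le t\}$. By lower semicontinuity,
\[
J(\Om)-\sigma't+\sqrt t\,|G_\infty\setminus\Om|\le\liminf m(b)\le J(\Om)+\sigma't .
\]
Hence we can fix $\Lambda$ so that $m(0)-m(t)\le3\sigma't$, and so that $|G\Delta\Om|\le3\sigma'\sqrt t$ for all $b$ and all minimizers $G$.

The function $m$ is non-increasing, so it is differentiable at some $b\in(0,t)$ with $-m'(b)\le3\sigma'$. Let $G$ minimize $I_b$. Since $I_{b'}(G)\ge m(b')$ for $b'>b$, with equality at $b'=b$, differentiation gives the first of the bounds
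\begin{equation}\label{G}
\Lambda\,|G\cap\{d>b\}|\le3\sigma',\qquad\tilde\F(G)\le\F(\Om)+C\sigma'\sqrt t .
\end{equation}
The second follows from $I_b(G)\le I_b(\Om)$. Let $w_0=\Lambda(d-b)^+$. For a.e.\ $\tau>b$, comparison with $G\cap\{d<\tau\}$ gives
\[
\int_{\pa^*G\cap\{d>\tau\}}\tilde F(\nu)\le C\,\Hm^n(G\cap\{d=\tau\})+\int_{G\cap\{d>\tau\}}(n-w_0).
\]
We multiply by $\Lambda$ and integrate over $\tau>b$. As $w_0(n-w_0)\le n^2/4$, we find
\begin{equation}\label{w}
\int_{\pa^*G}w_0\,\tilde F(\nu)\le C\Lambda\,|G\cap\{d>b\}|+\int_{G\cap\{d>b\}}w_0(n-w_0)\le C\sigma' .
\end{equation}
With $w=w_0+\sqrt t$, minimality also gives
\begin{equation}\label{outward}
\tilde\F(G')-\tilde\F(G)\ge\int_{G'\setminus G}(n-w)\qquad\text{for all bounded }G'\supset G .
\end{equation}

\step{two} The set $G$ minimizes $\tilde\F$ up to a locally bounded volume term. It therefore satisfies the usual volume and perimeter density estimates at boundary points; see \cite[Theorem 21.11]{Mag}, whose proof applies to $\tilde\F$. In particular we may take $G$ open, with $\pa G=\overline{\pa^*G}$ and $\Hm^n(\pa G\setminus\pa^*G)=0$.

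The function $v=-\dist(\cdot,\R^{n+1}\setminus G)$ is locally semiconvex in $G$, so it has a second order expansion at a.e.\ $x\in G$. At such points we claim that
\begin{equation}\label{visc}
\tr\big(\na^2\tilde F(\na v)\na^2v\big)\ge n-w-\Lambda|v| .
\end{equation}
Let $y_0\in\pa G$ be nearest to $x$, let $\kappa>0$, and set
\[
q(y)=\na v(x)\cdot(y-y_0)+\tfrac12\na^2v(x)[y-y_0,y-y_0]+2\kappa|y-y_0|^2 .
\]
If $y\notin G$, then $v(x+y-y_0)\ge v(x)$. Hence $q\ge\kappa|y-y_0|^2$ on $B\setminus G$, for a small ball $B$ centered at $y_0$ on which $\na q\neq0$. As $c\to0^+$, the sets $E_c=(B\cap\{q<c\})\setminus G$ thus shrink to $y_0$, and they have positive measure. The field $Z=\na\tilde F(\na q)$ satisfies $Z\cdot\xi\le\tilde F(\xi)$ for all $\xi$, with equality for $\xi=\na q$. For a.e.\ small $c$, the divergence theorem and \eqref{outward} give
\[
\int_{E_c}\Div Z\ge\tilde\F(G\cup E_c)-\tilde\F(G)\ge\int_{E_c}(n-w).
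\]
So $\Div Z(y_0)\ge n-w(y_0)$. Letting $\kappa\to0$, and using that $w$ is $\Lambda$-Lipschitz, we get \eqref{visc}.

\step{three} A compact rectifiable set with a uniform lower density bound has Minkowski content equal to its Hausdorff measure \cite[Theorem 2.104]{AFP}. We apply this to $\pa G$. By the coarea formula and lower semicontinuity, the inner and the outer lower contents are both at least $\Hm^n(\pa G)$. Hence $|\{-\tau<v<0\}|/\tau\to\Hm^n(\pa G)$ as $\tau\to0$. The functions $\min\{1,(|v|/\tau-1)^+\}$ thus converge to $1_G$ strictly in $BV$. By Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP},
\begin{equation}\label{resh}
\lim_{\tau\to0}\frac1\tau\int_{\{-2\tau<v<-\tau\}}\zeta\,\tilde F(\na v)=\int_{\pa G}\zeta\,\tilde F(\nu)\qquad\forall\zeta\in C(\R^{n+1}).
\end{equation}

Let $v_j$ be mollifications of $v$. On compact subsets of $G$, the Hessians $\na^2v_j$ are uniformly bounded from below, and $(\na v_j,\na^2v_j)\to(\na v,\na^2v)$ a.e. Since $\tilde F\,\na^2\tilde F$ is bounded and non-negative, the functions $(n-\Div\na\tilde F(\na v_j))^+\tilde F(\na v_j)$ are uniformly bounded there. By Sard's theorem, $G_c=\{v_j<c\}$ is smooth for a.e.\ $c$. Let first $j\to\infty$ and then $\tau\to0$, and write $o(1)$ for errors vanishing in this limit. The coarea formula, dominated convergence, \eqref{visc} and \eqref{resh} give
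\[
\frac1\tau\int_{-2\tau}^{-\tau}\tilde\F(G_c)\,dc=\tilde\F(G)+o(1),\qquad
\frac1\tau\int_{-2\tau}^{-\tau}dc\int_{\pa G_c}\big(n-H^{\tilde F}_{G_c}\big)^+\tilde F(\nu)\le\int_{\pa G}w\,\tilde F(\nu)+o(1).
\]
Uniformly in $c$ we have $|G_c\Delta G|=o(1)$, and so $\tilde\F(G_c)\ge\tilde\F(G)-o(1)$. By Chebyshev's inequality we can choose $\tau$, $j$ and a regular value $c$ such that
\[
|G_c\Delta G|\le t,\qquad\tilde\F(G_c)\le\tilde\F(G)+t,\qquad\int_{\pa G_c}\big(n-H^{\tilde F}_{G_c}\big)^+\tilde F(\nu)\le3\int_{\pa G}w\,\tilde F(\nu)+t .
\]
We take $F_h=\tilde F$ and $\Om_h=G_c$ along a sequence $t\to0$. The conclusion follows from \eqref{G}, \eqref{w} and the lower semicontinuity of $\F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm general}]
By Section \ref{sec basic} we may assume $B_1\subset K\subset B_{n+1}$, and clearly also $|\Om|>0$. Apply Proposition \ref{prop smooth} to the pairs $(F_h,\Om_h)$ of Proposition \ref{prop approx}, and pass to the limit with Lemma \ref{lemma closure}. This gives the required bound for $\int|1_\Om-\sum_i1_{x_i+K}|$ and for $|\F(\Om)-(n+1)|\Om||$. To conclude, note that
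\[
\big|\F(\Om)-L\,\F(K)\big|\le\big|\F(\Om)-(n+1)|\Om|\big|+(n+1)\big||\Om|-L|K|\big| .\qedhere
\]
\end{proof}

\subsection{Lipschitz sets}\label{sec lip}
Theorem \ref{thm main} follows from Theorem \ref{thm general} and the next proposition.

\begin{proposition}\label{prop slope}
If $\Om$ is a bounded open Lipschitz set with $F$-mean curvature $H\in L^1(\pa\Om)$, then $\sigma_F(\Om)\le\delta_F^+(\Om)$.
\end{proposition}

\begin{proof}
{\it Step one}: We construct local calibrations. Consider a cylinder in which $\Om=\{x_{n+1}<h(x')\}$, where $h$ is Lipschitz and its graph stays away from the top and the bottom. Let $\pi(x)=(x',h(x'))$ and $Z=N\circ\pi=(Z',Z_{n+1})$. Testing \eqref{def H} with fields that are vertical and independent of $x_{n+1}$ near the graph, we find
\[
\Div Z=\Div_{x'}Z'=H\circ\pi .
\]
Let $\chi\ge0$ be smooth and compactly supported in the cylinder. Mollifications of $Z$ take values in $\overline K$, so for every set $G$ of finite perimeter
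\begin{equation}\label{calib}
\int_G\Div(\chi Z)\le\int_{\pa^*G}\chi\,F(\nu).
\end{equation}
Equality holds for $G=\Om$. Indeed, testing the equation for $Z'$ with the Lipschitz function $x'\mapsto\int_{-\infty}^{h(x')}\chi\,dx_{n+1}$ gives
\[
\int_\Om\Div(\chi Z)=\int\chi(x',h)\,Z\cdot(-\na h,1)\,dx'=\int_{\pa\Om}\chi\,F(\nu).
\]

Let $S_t=(\Om+t(K-K))\setminus\Om$, and let $W(\xi)=F(\xi)+F(-\xi)$ be the support function of $K-K$. For small $t$, the section of $S_t$ above $x'$ is an interval starting at $h(x')$. Its length is $O(t)$ uniformly, and equals $t\,W(-\na h,1)+o(t)$ wherever $h$ is differentiable. By dominated convergence, for $k\in L^1(\pa\Om)$ and $\zeta$ continuous with compact support in the cylinder,
\begin{equation}\label{strip}
\lim_{t\to0}\frac1t\int_{S_t}\zeta\,k\circ\pi=\int_{\pa\Om}\zeta\,k\,W(\nu).
\end{equation}

\step{two} Cover $\pa\Om$ by finitely many such cylinders, with maps $\pi_i$ and fields $Z_i$. Choose subordinate cutoffs $\chi_i\ge0$ with $\sum_i\chi_i=1$ near $\pa\Om$. If $t$ is small and $\Om\subset G\subset\Om\cup S_t$, then \eqref{calib} and its equality case give
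\[
\F(\Om)-\F(G)+n|G\setminus\Om|\le\int_{G\setminus\Om}\Big(n-\sum_i\Div(\chi_iZ_i)\Big)\le\int_{S_t}\sum_i\chi_i\,(n-H)^+\circ\pi_i+\int_{S_t}\Big|\sum_i\na\chi_i\cdot Z_i\Big| .
\]
By \eqref{strip}, the first term on the right is $t\,|K|\,\delta_F^+(\Om)+o(t)$. For the second, let $\tilde N$ be any continuous field on $\R^{n+1}$. As $\sum_i\na\chi_i=0$ on $S_t$, we may replace $Z_i$ by $Z_i-\tilde N$, and $|Z_i-\tilde N|\le|N-\tilde N|\circ\pi_i+o(1)$ there. By \eqref{strip},
\[
\limsup_{t\to0}\frac1t\int_{S_t}\Big|\sum_i\na\chi_i\cdot Z_i\Big|\le\sum_i\int_{\pa\Om}|\na\chi_i|\,|N-\tilde N|\,W(\nu).
\]
The right-hand side can be made arbitrarily small by the choice of $\tilde N$.
\end{proof}

\subsection{Proof of the corollaries}\label{sec cor}
Taking $X=x-x_0$ near $\overline\Om$ in \eqref{def H}, with $x_0\in\Om$, we obtain
\begin{equation}\label{minkid}
n\,\F(\Om)=\int_{\pa\Om}H\,(x-x_0)\cdot\nu .
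\end{equation}

\begin{proof}[Proof of Corollary \ref{cor compact}]
By \eqref{minkid}, $n\,|\F_h(\Om_h)-(n+1)|\Om_h||\le\diam(\Om_h)\int_{\pa\Om_h}|H_h-n|$. So in both cases $\F_h(\Om_h)-(n+1)|\Om_h|\to0$ and $\delta^+_{F_h}(\Om_h)\to0$. In particular the perimeters are bounded, and after translations a subsequence converges in measure to a set $\Om$. By Theorem \ref{thm main} and Lemma \ref{lemma closure}, $1_\Om=\sum_{i=1}^L1_{x_i+K}$ a.e. The open sets $x_i+K$ are therefore disjoint, and $\F_h(\Om_h)\to(n+1)|\Om|=L\,\F(K)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor critical}]
By \eqref{minkid} and the divergence theorem, $H^{F,0}_\Om$ is the average over $\Om$ of $\ell-g-\na g\cdot(x-x_0)/(n+1)$. Hence $|\ell-g-H^{F,0}_\Om|\le2\Lip(g)\diam(\Om)$ on $\pa\Om$. By the Wulff inequality, the dilation factor $H^{F,0}_\Om/n$ is at least $(|K|/|\Om|)^{1/(n+1)}$. So the $F$-mean curvature of $\Om^*$ differs from $n$ by at most $C|\Om|^{2/(n+1)}$. Since $\F(\Om^*)\le M$ and $H^{F,0}_{\Om^*}=n$, the claim follows from Theorem \ref{thm main}.
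\end{proof}

\end{document}
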